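# Simple Dehn fillings and volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that volumes of 3-manifolds glued along a surface satisfy a triangle inequality, with a universal constant, whenever the middle manifold is simple. It follows that a Dehn filling which leaves a piece of a hyperbolic manifold simple preserves a definite fraction of the volume outside that piece, however short the slope. If the piece is itself simple, this holds for one of any two slopes at distance $\Delta\ge 4$.

## §1. Introduction

All 3-manifolds in this paper are compact and orientable. Given a slope $r$ on a torus component of $\partial M$, we write $M(r)$ for the corresponding Dehn filling, and likewise when $r$ is a list of slopes on different tori. The minimal geometric intersection number of two slopes is denoted by $\Delta(r_1,r_2)$.

Call a 3-manifold *simple* if none of its components contains an essential sphere, disk, annulus or torus. By Thurston [Th2], a connected simple manifold with non-empty boundary, other than the ball, becomes hyperbolic with finite volume and totally geodesic boundary once its boundary tori are deleted. When $\partial M$ is empty or consists of tori, put $\operatorname{vol}(M)=v_3\|M\|$, where $\|M\|$ is the Gromov norm and $v_3$ is the volume of the regular ideal tetrahedron. This is the total volume of the hyperbolic pieces of $M$. If $N$ has boundary components of higher genus, $\operatorname{vol}(N)$ is half the volume of the double of $N$ along them.

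Most Dehn fillings of a simple manifold are simple, and a long series of papers determines how far apart the exceptions can be. The case of two annular fillings was settled by Gordon and Wu [GW3]. For a simple manifold with a boundary component of genus at least two, the outcome is that two non-simple fillings have $\Delta\le 3$.

It is natural to ask how much geometry survives a filling that creates no small surface, and the first test is volume. Filling never increases it [Th1, Proposition 6.5.2]. A definite fraction survives if the slopes are longer than $2\pi$ [FKP]; see [V] for recent estimates on drilling and filling. But the slopes with which the distance theorems are concerned are short. Our main result replaces length by simplicity.

**Theorem 1.1.** *There is a constant $C$ with the following property. Let $M$ be a hyperbolic 3-manifold whose boundary consists of tori. Let $N\subset M$ be a submanifold whose frontier is a non-empty closed incompressible surface $S$, with all components of genus at least two. Let $r$ consist of one slope on each torus of $\partial N$. If $N(r)$ is simple, then*
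$$\operatorname{vol}(M)\le C\,\big(\operatorname{vol}M(r)+\operatorname{vol}N\big).\tag{$*$}$$

The constant does not depend on the genus of $S$, the number of cusps, $N$, or the rest of $M$. Agol, Storm and Thurston [AST] bound $\operatorname{vol}M(r)$ below by the volumes of the pieces into which $S$ cuts $M(r)$. However, $\operatorname{vol}(M)$ can exceed the volumes of its own pieces by any amount, because of the way they are glued. Theorem 1.1 says that this excess survives too, up to a universal factor. The conclusion can fail when $N(r)$ is not simple (Proposition 6.2).

**Corollary 1.2.** *Let $M$ and $N$ be as above, with $N$ connected and simple and with exactly one torus in $\partial N$.*

1. *If $\Delta(r_1,r_2)\ge4$, then $(*)$ holds for $r_1$ or for $r_2$. Hence it holds for all but at most six slopes, which depend only on $N$.*
2. *If $M$ is the exterior of a knot in $S^3$, then $(*)$ holds for every slope $p/q$ with $|q|\ge3$.*

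For links lying on an acylindrical surface there is no error term, and distance one is enough.

**Theorem 1.3.** *There is a constant $C$ with the following property. Let $Y$ be a closed 3-manifold divided into two simple manifolds by a surface $S$ of genus at least two. Let $M$ be the exterior of a family of disjoint, non-parallel, essential curves on $S$. Let $r$ and $r'$ each consist of one slope on every torus of $\partial M$, meeting the slope of $S$ once. If $r$ and $r'$ differ on every torus, then*
$$\operatorname{vol}(M)\le C\,\big(\operatorname{vol}M(r)+\operatorname{vol}M(r')\big).$$

Both theorems follow from one inequality. Let $S$ be a closed oriented surface, possibly disconnected, whose components have genus at least two. An *$S$-manifold* is an oriented irreducible 3-manifold $X$ with incompressible boundary, together with an identification of $\partial X$ with the disjoint union of $S$ and some tori. For two $S$-manifolds put
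$$v(X,X')=\operatorname{vol}(X\cup_S -X').$$
This is symmetric in $X$ and $X'$.

**Theorem 1.4.** *There is a constant $C$, independent of $S$, such that if $X$, $X'$ and $Z$ are $S$-manifolds and $Z$ is simple with $\partial Z=S$, then*
$$v(X,X')\le C\,\big(v(X,Z)+v(Z,X')\big).$$

Volume estimates that take a gluing map into account are known for mapping tori of fixed genus [B], and for gluings of fixed pieces with bounded combinatorics [BMNS]. Our proof is closer to Agol's method of cutting Gromov cycles along a surface [A1], and to the extension of bounded cocycles by projecting to cosets and summing. That idea is used in [BBFIPP] for amenable edge groups, and in [HO] and [FPS] for hyperbolically embedded subgroups, with constants depending on the groups. Averaging over isometries is in the spirit of Thurston's smearing [Th1]. The new point is that the constants are universal.

These results fall short of the statement one would most like. That statement is that in every hyperbolic manifold of large volume, one of any two slopes at distance at least 3 keeps a definite fraction of all the volume. We cannot remove the term $\operatorname{vol}N$ from $(*)$, and Theorem 1.1 is empty if $M$ contains no closed essential surface. We do not know whether 4 is best possible in Corollary 1.2.

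Here is the idea of the proof of Theorem 1.4. Take efficient fundamental cycles for $Z\cup-X$ and $Z\cup -X'$, and cut them along $S$. Because $Z$ has no annuli, this multiplies their norms by a bounded factor. The two halves lying in $Z$ have different boundaries. We project their difference to every boundary plane of the universal cover of $Z$, and round the result to the tiles of a random tiling. On average only boundedly many projections of a simplex survive. This gives a short chain in $S$ along which the halves in $X$ and $X'$ can be joined.

Section 2 fixes notation and collects some lemmas. Section 3 contains the estimate on projections, and Section 4 uses it to push chains from $Z$ into $S$. In Section 5 we cut cycles along $S$. Section 6 proves Theorem 1.4 and shows that simplicity is needed. The applications to Dehn filling are in Section 7.

## §2. Preliminary Lemmas

From now on $C$ denotes a positive universal constant, whose value may change from one occurrence to the next.

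Let $U$ be an aspherical manifold. Define $C_k(U)$ to be the real vector space spanned by the $(k+1)$-tuples of points in the universal cover, taken modulo covering translations and alternating under permutations. If $U$ is disconnected, take the direct sum over its components. We give $C_k(U)$ the $\ell^1$ norm $|\cdot|$. Cochains are invariant alternating functions of tuples, with the supremum norm, also written $|\cdot|$. Our fundamental groups are torsion free, so the chain groups of the universal cover are free modules.

If $V\subset U$ is an aspherical, $\pi_1$-injective submanifold, then $C_*(V)$ is the subcomplex spanned by the tuples that lie in a single component of the preimage of $V$. Sending a lifted singular simplex to its vertices is a chain map. In the other direction, tuples can be spanned inductively by singular simplices, inside the preimage of $V$ whenever the tuple belongs to $C_*(V)$, and then alternated. These maps are inverse homotopy equivalences of pairs, and neither increases norms. So our complexes compute homology and the Gromov norm; see [F]. A *fundamental cycle* of a manifold with boundary always means a relative one.

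**Lemma 2.1.** *If $z\in C_2(U)$ is a boundary, then*
$$\inf\{|e| : \partial e=z\}=\max\{\beta(z):\beta\in C^2(U),\ |\delta\beta|\le1\}.$$

*Proof.* The left side is a seminorm on the space of boundaries, and it clearly dominates the right side. By the Hahn–Banach theorem there is a linear functional on that space which is dominated by the seminorm and agrees with it at $z$. Any linear extension of it to $C_2(U)$ is a suitable $\beta$. ∎

Fix the tiling of $\mathbb H^2$ by regular heptagons with angles $2\pi/3$. Its symmetry group $\Lambda$ is a cocompact lattice. By the *random tiling* we mean its image under an element of $\operatorname{Isom}(\mathbb H^2)/\Lambda$ chosen according to the invariant probability measure. The law of the random tiling is invariant under all isometries, and a given point almost surely lies in exactly one tile. For a length $a$, write $\bar a=\min(a,1)$.

**Lemma 2.2.** *Suppose a triangle in $\mathbb H^2$ has shortest side $a$ and longest side $c$. The probability that its vertices lie in three different tiles is at most $C\bar a\bar c$.*

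*Proof.* Consider a $\Lambda$-invariant family of geodesic arcs with total length $\ell$ modulo $\Lambda$. By the Crofton formula, the expected number of points in which its random translate crosses a fixed segment of length $a$ is a constant times $a\ell$.

If the vertices lie in different tiles, then the shortest side crosses the 1-skeleton. So the probability is at most $C\bar a$, which suffices when $c$ is bounded below.

When $c$ is small enough, a set of diameter $c$ that meets three tiles lies within distance $Cc$ of a vertex of the tiling. The shortest side then crosses the part of the 1-skeleton within $Cc$ of the vertices. That part has length at most $Cc$ modulo $\Lambda$, so the probability is at most $Cac$. ∎

The next lemma gathers the known distance bounds in the form we need.

**Lemma 2.3.** *Let $N$ be a connected simple manifold with a boundary component of genus at least two. Let $r_1,r_2$ be slopes on a torus of $\partial N$ such that neither $N(r_1)$ nor $N(r_2)$ is simple. Then $\Delta(r_1,r_2)\le3$. If $N(r_1)$ is $\partial$-reducible, then $\Delta(r_1,r_2)\le2$.*

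*Proof.* If one filling contains an essential sphere, the distance is at most 3, and if one contains an essential disk, it is at most 2. See the table in [Go2], the last entry of which is proved in [GW2]. Otherwise each filling contains an essential annulus or torus. The simple manifolds with two such fillings at distance at least 4 are classified in [Go1], [GW1], [GW3] and [GW4], and each of them is bounded by tori. ∎

## §3. Projections to boundary planes

Let $W\subset\mathbb H^3$ be the complement of a family of disjoint open half-spaces. For each boundary plane $\Pi$ of $W$, let $\pi_\Pi$ be the nearest point projection to $\Pi$. Let $D_\Pi$ be the open disk at infinity of the half-space behind $\Pi$. These disks are disjoint.

For $x_0,x_1,x_2\in W$, let $p_\Pi(x_0,x_1,x_2)$ be the probability that the three points $\pi_\Pi(x_i)$ lie in different tiles of the random tiling of $\Pi$.

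We shall use two standard facts. Along a unit speed geodesic in $W$, the function $f=\sinh d(\cdot,\Pi)$ satisfies $f''=f$. Also, if $m\in W$ is at distance $h$ from $\Pi$, then the visual probability measure $\nu_m$ satisfies
$$\nu_m(D_\Pi)=\frac1{1+e^{2h}}.$$

**Lemma 3.1.** *If a geodesic segment in $W$ is at distance $h$ from $\Pi$, and its projection to $\Pi$ has length $\ell$, then $\bar\ell\le 8e^{-h}$.*

*Proof.* We may assume $e^h\ge8$. Parametrize the segment so that $f$ is least at $s=0$. Then $f(s)\ge\sinh h\cosh s$. The differential of $\pi_\Pi$ has norm $1/\cosh d(\cdot,\Pi)\le1/f$. Hence
$$\ell\le\int_{-\infty}^{\infty}\frac{ds}{\sinh h\cosh s}=\frac{\pi}{\sinh h}\le 8e^{-h}.\qquad∎$$

**Proposition 3.2.** *For any $x_0,x_1,x_2\in W$, we have $\sum_\Pi p_\Pi(x_0,x_1,x_2)\le C$.*

*Proof.* Choose a point $o$ in the geodesic triangle $x_0x_1x_2$ that is within distance 1 of a point $m_{ij}$ on each side $[x_i,x_j]$. Call the segments $[o,x_i]$ the *legs*. They lie in $W$, since $W$ is convex. Each of the segments $[m_{ij},x_i]$ and $[o,x_i]$ lies in the 1-neighborhood of the other.

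Fix $\Pi$. Let $h_-$ and $h_+$ be the least and the greatest of the distances from $\Pi$ to the three sides. By Lemmas 2.2 and 3.1,
$$p_\Pi\le Ce^{-h_+-h_-}.$$
Let $t$ be the distance from $\Pi$ to the union of the legs, and let $R=d(o,\Pi)$. Then $t\le h_-+1$.

We claim that $R\le h_++3$. Each side $[x_i,x_j]$ has a point within $h_+$ of $\Pi$, so leg $i$ or leg $j$ has a point within $h_++1$ of $\Pi$. No index belongs to all three sides, so two different legs, say $i$ and $j$, have such points. Then both $[m_{ij},x_i]$ and $[m_{ij},x_j]$ come within $h_++2$ of $\Pi$. By convexity of the distance to $\Pi$, so does $m_{ij}$. This proves the claim, and gives
$$p_\Pi\le Ce^{-R-t}.\tag{1}$$

Choose a leg at distance $t$ from $\Pi$, and parametrize it by arc length from $o$. Let $s$ be the first parameter at which $f\le1+\sinh t$. If $s>0$, then $f(s)=1+\sinh t$ and $f'(s)\le0$, so
$$\sinh R=f(0)\ge(1+\sinh t)\cosh s.$$
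If $s=0$ we simply have $R\ge t$. In both cases
$$e^R\ge\tfrac12e^{t+s}.\tag{2}$$

Let $k=\lfloor s\rfloor$, and let $m$ be the point of this leg with parameter $k$. Then $d(m,\Pi)\le t+2$. By (1) and (2),
$$p_\Pi\le Ce^{-k}e^{-2t}\le Ce^{-k}\,\nu_m(D_\Pi).$$

The point $m$ depends only on the leg and on $k$. Since the disks $D_\Pi$ are disjoint, the planes assigned to a given leg and a given $k$ contribute at most $Ce^{-k}$ in total. Now sum over the three legs and over $k\ge0$. ∎

## §4. Pushing chains into the boundary

In this section and the next, $Z$ is a simple $S$-manifold with $\partial Z=S$, carrying its hyperbolic metric with geodesic boundary. The universal cover of each component of $Z$ is a set $W$ as in Section 3. Since $Z$ is compact, any two boundary planes of $W$ have a unique common perpendicular.

**Lemma 4.1.** *Let $\omega\in C^3(S)$ be a cocycle with $|\omega|\le1$. There exist a cocycle $\Omega\in C^3(Z)$ and a cochain $b\in C^2(S)$, both of norm at most $C$, such that $\Omega|_S=\omega+\delta b$.*

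*Proof.* We may assume $Z$ is connected. Choose a base point in each component of $S$. Using Borel fundamental domains, choose an equivariant Borel map $\rho$ that sends each point of $\partial W$ to a lift of a base point on the same plane.

For a boundary plane $\Pi$ and $x\in W$, let $f_\Pi(x)$ be the image under $\rho$ of the center of the random tile containing $\pi_\Pi(x)$. This random point of $\Pi$ takes only countably many values, so the following expectation is defined:
$$\Omega_\Pi(x_0,\dots,x_3)=\mathbb E\,\omega\big(f_\Pi(x_0),\dots,f_\Pi(x_3)\big).$$
Each $\Omega_\Pi$ is a cocycle on $W$. Because $\omega$ is alternating,
$$|\Omega_\Pi(x_0,\dots,x_3)|\le p_\Pi(x_0,x_1,x_2).$$
By Proposition 3.2, the series $\Omega=\sum_\Pi\Omega_\Pi$ converges absolutely to a cocycle of norm at most $C$. It is invariant under $\pi_1Z$, because $\rho$ is equivariant and the law of the tiling is invariant under isometries.

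Now restrict to tuples lying on one boundary plane $\Pi_0$. For $\Pi\neq\Pi_0$, let $y_\Pi\in\Pi$ be the foot of the common perpendicular of $\Pi$ and $\Pi_0$, and put
$$b_\Pi(x_0,x_1,x_2)=\mathbb E\,\omega\big(y_\Pi,f_\Pi(x_0),f_\Pi(x_1),f_\Pi(x_2)\big).$$
The cocycle identity gives $\delta b_\Pi=\Omega_\Pi$, and again $|b_\Pi(x_0,x_1,x_2)|\le p_\Pi(x_0,x_1,x_2)$.

For the plane $\Pi_0$ itself, let $b_{\Pi_0}$ be the alternation of the prism cochain
$$(x_0,x_1,x_2)\mapsto\sum_{j=0}^2(-1)^j\,\mathbb E\,\omega\big(x_0,\dots,x_j,f_{\Pi_0}(x_j),\dots,f_{\Pi_0}(x_2)\big).$$
Then $\delta b_{\Pi_0}=\Omega_{\Pi_0}-\omega$ and $|b_{\Pi_0}|\le3$.

Define $b=\sum_\Pi b_\Pi$ on triples in $\Pi_0$. Proposition 3.2 gives $|b|\le C$. The construction commutes with covering translations as $\Pi_0$ varies, so $b\in C^2(S)$, and $\Omega|_S=\omega+\delta b$. ∎

**Proposition 4.2.** *Let $c\in C_3(Z)$. Suppose $z=\partial c$ lies in $C_2(S)$ and is null-homologous in $S$. Then $z=\partial e$ for some $e\in C_3(S)$ with $|e|\le C|c|$.*

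*Proof.* Let $\beta\in C^2(S)$ satisfy $|\delta\beta|\le1$, and apply Lemma 4.1 to $\omega=\delta\beta$. Since $H^3(Z;\mathbb R)=0$, we have $\Omega=\delta B$ for some $B\in C^2(Z)$. The cochain $B|_S-\beta-b$ is a cocycle on $S$, so it vanishes on $z$. Therefore
$$\beta(z)=B(z)-b(z)=\Omega(c)-b(z)\le C|c|+C|z|.$$
As $|z|\le4|c|$, the result follows from Lemma 2.1. ∎

## §5. Cutting cycles

Let $X$ be any $S$-manifold, and let $Y=Z\cup_S-X$. Thus $\partial Y$ is the union of the tori in $\partial X$. We may treat the components of $Y$ separately, so assume that $Y$ is connected.

The preimage of $S$ is a union of planes, which cut $\widetilde Y$ into *$X$-chambers* and *$Z$-chambers*. We take chambers to be closed. They are the vertices of a tree whose edges are the planes. Let $\mathcal O$ be the set of points of $\widetilde Y$ that lie in no $Z$-chamber. It contains $\partial\widetilde Y$.

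For distinct $x,y\in\mathcal O$, define the *path* from $x$ to $y$ to be the following sequence of points. It starts at $x$ and ends at $y$. For each $Z$-chamber crossed by the geodesic of the tree between their chambers, it contains, in order, the two ends of the common perpendicular of the planes of entry and exit. Consecutive points of a path lie in a common chamber. The construction is equivariant, and reversing a path gives the path from $y$ to $x$.

Let $\sigma\subset\mathcal O$ have at most four points, and let $H(\sigma)$ be the smallest subtree containing their chambers. For a chamber $U$ of $H(\sigma)$, let $V(U)$ be the set of points of $U$ that belong to $\sigma$ or to a path between two points of $\sigma$. There are at most six paths, so $V(U)$ has at most 12 elements.

Let $K(\sigma)$ be the union of the abstract simplices with vertex sets $V(U)$. It depends equivariantly on $\sigma$, and $K(\sigma')\subset K(\sigma)$ when $\sigma'\subset\sigma$.

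**Lemma 5.1.** *The complex $K(\sigma)$ has a subcomplex $K_0(\sigma)$, with at most 144 vertices, that supports every cycle of positive dimension. Every such cycle $z$ bounds a chain in $K(\sigma)$ of norm at most $C|z|$.*

*Proof.* The simplices of two adjacent chambers of $H(\sigma)$ meet in a non-empty face, namely the set of path points on their common plane. Simplices of non-adjacent chambers are disjoint. So the union of the simplices over any subtree of $H(\sigma)$ is contractible.

Call a chamber of $H(\sigma)$ *special* if it contains a point of $\sigma$, or has valency at least three in $H(\sigma)$, or is adjacent to a $Z$-chamber of valency at least three. The tree $H(\sigma)$ has at most four leaves. Hence it has at most two vertices of valency at least three, and their valencies sum to at most six. So there are at most 12 special chambers. Let $K_0(\sigma)$ be the union of their simplices.

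If a $Z$-chamber has valency two, then all paths through it use the same common perpendicular. Each of its two planes therefore carries just one vertex of $K(\sigma)$. Now a non-special chamber is either a $Z$-chamber of valency two, or an $X$-chamber of valency two lying between two such $Z$-chambers. In either case its simplex is a single edge, and this edge separates $K(\sigma)$. It follows that all cycles of positive dimension are supported in $K_0(\sigma)$.

The components of $K_0(\sigma)$ are contractible, and there are only finitely many isomorphism types of complexes with at most 144 vertices. This gives the uniform bound on fillings. ∎

**Proposition 5.2.** *Let $c$ be a fundamental cycle of $Y$. There are fundamental cycles $c_Z$ of $Z$ and $c_X$ of $X$ such that*
$$\partial c_X-\partial c_Z\in C_2(\partial Y)\qquad\text{and}\qquad|c_Z|+|c_X|\le C|c|.$$

*Proof.* Put $\mathcal C_*=C_*(Z)+C_*(X)\subset C_*(Y)$, and note that $C_*(Z)\cap C_*(X)=C_*(S)$. Upstairs, $\mathcal C_*$ is the chain complex of a tree of simplices glued along simplices. It is therefore acyclic, and the inclusion $\mathcal C_*\to C_*(Y)$ induces isomorphisms on homology, both absolute and relative to $\partial Y$.

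We define an equivariant chain map $\varphi$ in degrees at most 3, on tuples $\sigma$ of points of $\mathcal O$, with $\varphi(\sigma)$ supported in $K(\sigma)$. In degree 0 it is the identity. In degree 1 it sends a pair to the sum of the edges of its path.

For a triple $\sigma$, the cycle $\varphi(\partial\sigma)$ has coefficients of absolute value at most 3 and is supported in $K_0(\sigma)$. Its norm is therefore at most $C$. By Lemma 5.1 it bounds a chain $\varphi(\sigma)$ of norm at most $C$. For a quadruple, $\varphi(\partial\sigma)$ is then a 2-cycle of norm at most $C$, and we fill it in the same way. We make these choices for one tuple in each orbit and extend equivariantly. If $\sigma$ lies in a single chamber, then $K(\sigma)$ is the simplex $\sigma$, and $\varphi(\sigma)=\sigma$.

Extend $\varphi$ to all tuples by first applying an equivariant retraction of sets $\widetilde Y\to\mathcal O$. We obtain a chain map into $\mathcal C_*$, of norm at most $C$ in degree 3, which is the identity on $C_*(\partial Y)$. As a map to $C_*(Y)$, it is chain homotopic to the identity by a homotopy that vanishes on $C_*(\partial Y)$. This is because the complex upstairs is free and acyclic. Hence $\varphi(c)$ is a fundamental cycle of $Y$ lying in $\mathcal C_3$.

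Write $\varphi(c)=c_Z-c_X$ by sorting its terms according to their chambers. Then $|c_Z|+|c_X|\le C|c|$ and $\partial c_X-\partial c_Z\in C_2(\partial Y)$. In particular $\partial c_Z\in C_2(S)$.

Finally, $\varphi(c)$ is homologous in $(\mathcal C_*,C_*(\partial Y))$ to a fundamental cycle coming from a triangulation in which $S$ is a subcomplex. Reducing modulo $C_*(X)$, and modulo $C_*(Z)+C_*(\partial Y)$, shows that $c_Z$ and $c_X$ are fundamental cycles. ∎

## §6. The triangle inequality

*Proof of Theorem 1.4.* Let $c$ and $c'$ be fundamental cycles of $Z\cup-X$ and $Z\cup-X'$. Proposition 5.2 gives pairs $(c_Z,c_X)$ and $(c'_Z,c_{X'})$.

Both $\partial c_Z$ and $\partial c'_Z$ represent $[S]$. So Proposition 4.2, applied to $c_Z-c'_Z$, gives $e\in C_3(S)$ with
$$\partial e=\partial c_Z-\partial c'_Z,\qquad |e|\le C(|c|+|c'|).$$
The boundary of $c_X-e-c_{X'}$ lies on the boundary tori of $X\cup-X'$. This chain restricts to the fundamental classes of $X$ and $-X'$, so it is a fundamental cycle of $X\cup -X'$. Its norm is at most $C(|c|+|c'|)$. Take the infimum over $c$ and $c'$. ∎

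For an orientation preserving homeomorphism $\psi$ of $S$, let $X_\psi$ be $X$ with its boundary identification changed by $\psi$. Then $v(X_\psi,X'_\psi)=v(X,X')$. Let $S_\psi$ be the mapping torus of $\psi$.

**Lemma 6.1.** *If $Z$ is simple with $\partial Z=S$, then $\operatorname{vol}(S_\psi)\le C\,v(Z,Z_\psi)$.*

*Proof.* Apply Proposition 5.2 to a fundamental cycle $c$ of $Z\cup-Z_\psi$. We obtain two fundamental cycles of $Z$, of norm at most $C|c|$, whose boundaries are $z$ and $\psi_*z$ for some $z\in C_2(S)$. By Proposition 4.2, $\psi_*z-z$ bounds a chain in $S$ of norm at most $C|c|$. This chain and the prism over $z$, which has norm at most $3|z|\le C|c|$, form a fundamental cycle of $S_\psi$. ∎

**Proposition 6.2.** *There exist a simple manifold $N$, a slope $r$, and hyperbolic manifolds $M_k\supset N$ as in Theorem 1.1, such that $M_k(r)$ is independent of $k$ while $\operatorname{vol}(M_k)\to\infty$.*

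*Proof.* Let $H$ be a handlebody of genus two with boundary $S$. By [My] it contains a knot with simple exterior $N$. Let $r$ be the meridian, so that $N(r)=H$. Choose a slope $s$ for which $Z=N(s)$ is simple, and a pseudo-Anosov map $\psi$ of $S$ that extends over $H$ [FL].

The manifold $M_k=N\cup-Z_{\psi^k}$ is a union of simple manifolds along an incompressible surface, so it is hyperbolic. Since $\psi$ extends over $H$, we have $M_k(r)\cong H\cup-Z$. On the other hand, by Lemma 6.1,
$$\operatorname{vol}(M_k)\ge\operatorname{vol}M_k(s)=v(Z,Z_{\psi^k})\ge k\operatorname{vol}(S_\psi)/C,$$
and $\operatorname{vol}(S_\psi)>0$. ∎

## §7. Dehn fillings

*Proof of Theorem 1.3.* Let $K\subset S$ be the family of curves. On each torus of $\partial M$, changing one slope that meets the slope of $S$ once into another amounts to regluing by a power of the Dehn twist along the corresponding curve. So there are simple $S$-manifolds $E,E'$ with
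$$M(r)=E\cup-E',\qquad M(r')=E_\tau\cup-E'.$$
Here $\tau$ is a product of twists along the components of $K$, with exponents $k_i\ne0$. Put $V=\operatorname{vol}M(r)+\operatorname{vol}M(r')$.

Theorem 1.4, with $Z=E'$, gives $v(E,E_\tau)\le CV$. With $Z=E_{\tau^j}$ it gives
$$v(E,E_{\tau^{2j}})\le 2C\,v(E,E_{\tau^j}).$$
Applying this three times, we get $v(E,E_{\tau^8})\le CV$.

Let $M_0$ be the exterior of $K$ in the double $E\cup-E$. Since $E$ is simple and the curves of $K$ are essential and non-parallel, $E$ has a hyperbolic structure in which $K$ is parabolic and $S-K$ is totally geodesic [Th2]. Its double is $M_0$, which is therefore hyperbolic.

Choose disjoint cusp neighborhoods in $M_0$ on which every slope has length at least 1. These exist by Shimizu's lemma. On the $i$-th cusp, the reflection of $M_0$ preserves the slope $\lambda_i$ of $S$ and reverses the meridian $\mu_i$, so these two are orthogonal. The manifold $E\cup-E_{\tau^8}$ is obtained by filling the slopes $\mu_i\pm8k_i\lambda_i$, each of which has length at least 8.

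By [FKP, Theorem 1.1], filling slopes of length at least $\ell>2\pi$ keeps at least the fraction $(1-4\pi^2/\ell^2)^{3/2}$ of the volume. For $\ell=8$ this exceeds $1/5$. Hence
$$\operatorname{vol}(M_0)\le5\,v(E,E_{\tau^8})\le CV.$$

Finally, let $N$ be the exterior in $E$ of a copy of $K$ pushed into the interior. It is an $S$-manifold, with $N\cup-E\cong M_0$ and $N\cup-E'\cong M$. Theorem 1.4, with $Z=E$, gives
$$\operatorname{vol}(M)=v(N,E')\le C\big(v(N,E)+v(E,E')\big)=C\big(\operatorname{vol}M_0+\operatorname{vol}M(r)\big)\le CV.\qquad∎$$

It remains to prove the main theorem, whose statement we recall.

**Theorem 1.1.** *There is a constant $C$ with the following property. Let $M$ be a hyperbolic 3-manifold whose boundary consists of tori. Let $N\subset M$ be a submanifold whose frontier is a non-empty closed incompressible surface $S$, with all components of genus at least two. Let $r$ consist of one slope on each torus of $\partial N$. If $N(r)$ is simple, then*
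$$\operatorname{vol}(M)\le C\,\big(\operatorname{vol}M(r)+\operatorname{vol}N\big).$$

*Proof.* Let $X$ be the closure of $M-N$, with its orientation reversed. Then $N$ and $X$ are $S$-manifolds, and $Z=N(r)$ is a simple $S$-manifold with $\partial Z=S$. We have $v(N,X)=\operatorname{vol}(M)$ and $v(Z,X)=\operatorname{vol}M(r)$.

The manifold $N\cup-Z$ is a Dehn filling of the double of $N$ along $S$. Since filling does not increase the Gromov norm, $v(N,Z)\le2\operatorname{vol}(N)$. Now apply Theorem 1.4. ∎

*Proof of Corollary 1.2.* By Lemma 2.3, the slopes $r$ for which $N(r)$ is not simple are at pairwise distance at most 3. Such a set has at most six elements [A2, Lemma 8.2]. Theorem 1.1 applies to every other slope, which proves (1).

For (2), let $\mu$ be the meridian. The surface $S$ compresses in $S^3=M(\mu)$, but not in the closure of $M-N$, so $N(\mu)$ is $\partial$-reducible. Since $\Delta(\mu,p/q)=|q|\ge3$, Lemma 2.3 shows that $N(p/q)$ is simple. Theorem 1.1 again applies. ∎
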